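\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\renewcommand{\S}{{\mathbb{S}}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\CP}[1]{{\C\mathbb{P}^{#1}}}
\newcommand{\abs}[1]{{\left\lvert #1\right\rvert}}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Factorisation of symplectic wall crossings into smooth blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a weak factorisation theorem in symplectic geometry. If two
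  closed symplectic manifolds are joined by wall crossings of
  Hamiltonian circle actions, with arbitrary weights and through
  arbitrary orbifolds, then they are joined by deformations and by
  ordinary blow-ups and blow-downs along smooth submanifolds.

  As applications, we show that the resolutions of different regular
  reduced spaces are birational, that every closed Hamiltonian
  $\S^1$--manifold is birational to the product of its minimum with a
  projective space, and that every invariant which is additive under
  blow-ups localises to the fixed point set.
\end{abstract}

\maketitle

\section{Introduction}

A reduced space changes when the value of the moment map passes a
critical level. For a circle action that is free away from its fixed
points, Guillemin and Sternberg \cite{GS} showed that the change is a
blow-up followed by a blow-down. Their theorem is the basis of the
notion of \emph{birational equivalence} of symplectic manifolds
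\cite{HLR,LR}.

For a general action the reduced spaces are orbifolds and the blow-ups
are weighted \cite{Godinho}. Niederkrüger and Pasquotto \cite{NP,NP2}
resolved the singularities of each single reduced space, and other
classes of symplectic orbifolds are resolved in
\cite{CFM,Chen,MR,MMR}. These results do not compare the resolutions
on the two sides of a wall. There are thus two birational geometries,
one for manifolds and one for orbifolds (see \cite{CDH}), and the
second might identify manifolds that the first keeps apart. We prove
that it does not (Theorem~\ref{main}). As far as we know, this is new
even for two smooth reductions of a manifold with isolated fixed
points.

It follows that a closed Hamiltonian $\S^1$--manifold is birational to
the product of its minimum with a projective space, and so to $\CP{n}$
if the minimum is a point. Since uniruledness is a birational
invariant \cite{HLR}, this strengthens McDuff's theorem that such
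manifolds are uniruled \cite{McDuff}. By keeping track of the centres
of the blow-ups, we also obtain a localisation formula for all
invariants that are additive under blowing up.

The algebraic counterpart of our theorem is the
$\pi$--desingularisation of Morelli \cite{Morelli}, on which the weak
factorisation theorem of \cite{AKMW,Wlodarczyk} rests. We do not use
these results. Our tools are symplectic cuts \cite{Lerman}, among them
the surgery of \cite{NP}, and an induction on the order of the
structure groups in the style of Newman's diamond lemma \cite{Newman}.
The blow-up in Section~\ref{sec: euclid} corresponds to Morelli's
subdivision at the midray of a circuit. The treatment of non-abelian
groups in Section~\ref{sec: nonabelian} uses the divisorial index of
Bergh and Rydh \cite{BR}, whose method was carried over to smooth
orbifolds by Abouzaid and Bai \cite{AB}.

\subsection{A wall crossing in dimension six}

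Consider an isolated fixed point with weights $(2,1,-1,-1)$ in a
Hamiltonian $\S^1$--manifold of dimension eight, and suppose that the
action is free outside the first coordinate axis. The reduced space
$M_-$ below the critical level is smooth. The reduced space $M_+$
above it has one singular point, modelled on $\C^3/\{\pm 1\}$.

Blow up the eight-manifold along $\{z_1=z_2=0\}$. This leaves $M_+$
unchanged and blows up a sphere in $M_-$. The fixed point is replaced
by two new ones, with weights
\begin{equation*}
  (1,1,-1,-1) \quad\text{and}\quad (2,-1,-1,-1)\;.
\end{equation*}
The first is covered by \cite{GS}. Crossing the second downwards blows
up the singular point of $M_+$ with weights
$(\frac12,\frac12,\frac12)$, and this is exactly the resolution
constructed in \cite{NP}. Hence the resolution of $M_+$ is birational
to $M_-$.

In general there are two further difficulties. Singular strata can run
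through the locus that is being modified, and different walls call for
different resolutions of the same stratum. Both are overcome by
exchanging the order of two blow-ups. The structure groups that appear
during the exchange are controlled by $2\times2$ determinants with
entries in $[0,1]$, and such determinants have absolute value at
most~$1$.

\section{Symplectic orbifolds and birational cobordisms}

Orbifolds are connected and effective unless we say otherwise. Each
can be presented as a quotient $P/G$ of a manifold by a locally free
action of a compact Lie group, for instance by means of the frame
bundle. A suborbifold is the image of a closed invariant submanifold.
The \textbf{order} of a point $x$ is the order of its structure group
$G_x$. For a compact subset $Z$, we write $\ord Z$ for the largest
order of its points, measured in the ambient orbifold. Two symplectic
orbifolds are \textbf{deformation equivalent} if, after a
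diffeomorphism, their forms are joined by a path of symplectic forms.

Ranks and codimensions are complex. We put $\S^1=\R/\Z$ and scale
Hermitian norms so that $w\abs{z}^2$ generates the flow $z\mapsto
e^{2\pi i wt}z$. We use the equivariant neighbourhood theorem, which
holds for orbifolds by the usual Moser argument (cf.~\cite{LT}). It
identifies a neighbourhood of a symplectic suborbifold with a
neighbourhood of the zero section of its normal bundle, equipped with
a minimal coupling form.

\begin{defi}
  A \textbf{cobordism} is a symplectic orbifold $W$ with a proper
  surjection $H$ onto an open interval, such that the flow of $H$ is an
  effective circle action. The components of the fixed point set are
  its \textbf{walls}.
\end{defi}

The levels of $H$ are connected and $H$ has no local extrema
\cite{LMTW}. For a regular value $c$ we write $M_c=H^{-1}(c)/\S^1$.
Between two consecutive critical values, these orbifolds are
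deformation equivalent. We shrink the interval whenever this is
convenient.

In a chart centred at a point $x$ of a wall $F$, the flow is linear,
commutes with $G_x$, and has its time one map in $G_x$. Its weights
$w_i$ are therefore rational. They are constant along $F$, and
$H=H(F)+\sum w_i\abs{z_i}^2$ near $F$. The normal bundle of $F$ splits
into non-zero subbundles $V_+$ and $V_-$ according to the sign of the
weights.

\subsection{Birational equivalence}

\begin{defi}
  Two closed symplectic orbifolds are \textbf{birational as orbifolds}
  if they are joined by a finite chain in which each step is a
  deformation or passes between two regular reduced spaces of a
  cobordism. Two closed symplectic manifolds are \textbf{birational},
  written $X\sim X'$, if they are joined by a finite chain of
  deformations and of ordinary blow-ups and blow-downs of manifolds
  along symplectic submanifolds.
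\end{defi}

\begin{theorem}\label{main}
  Two closed symplectic manifolds are birational if and only if they
  are birational as orbifolds. Every closed symplectic orbifold is
  birational as an orbifold to a manifold, which is therefore unique up
  to birational equivalence.
\end{theorem}

\subsection{Weighted blow-ups}

Let $Z\subset M$ be a connected symplectic suborbifold of positive
codimension. Suppose that its normal bundle is split into subbundles
with rational weights $a_i>0$, and that the flow of $\mu=\sum
a_i\abs{z_i}^2$ has period~$1$ on the orbifold. The \textbf{blow-up}
with centre $Z$, weights $a$ and small size $\epsilon$ is the
symplectic cut at $\mu=\epsilon$. In other words, a neighbourhood of
$Z$ is replaced by
\begin{equation*}
  \bigl\{(x,y)\in M\times\C \bigm| \mu(x)-\abs{y}^2=\epsilon\bigr\}/\S^1\;.
\end{equation*}
The exceptional divisor is $\{y=0\}$. The \textbf{proper transform} of
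a suborbifold preserved by the flow of $\mu$ is its cut. We call the
blow-up
\begin{equation*}
  \text{\textbf{ordinary} if all $a_i=1$,}\qquad
  \text{\textbf{mild} if all $a_i\le1$,}\qquad
  \text{\textbf{fractional} if all $a_i<1$.}
\end{equation*}
On a manifold the weights are integers, so mild blow-ups are ordinary.
We need four standard properties of cuts.

\begin{itemize}
\item[(B1)] Up to deformation, the blow-up does not depend on
  $\epsilon$ or on the tubular neighbourhood, and it does not change
  when $\omega$ and the splitting are deformed. Indeed, the choices
  can be joined by a path, which yields a smooth family of reductions
  at regular values.

\item[(B2)] An ordinary blow-up along a centre of codimension one is a
  deformation. Near the centre it replaces
  $\omega_Z+d(\abs{z}^2\alpha)$ by
  $\omega_Z+d((\abs{z}^2+\epsilon\rho)\alpha)$, where $\alpha$ is a
  connection form and $\rho$ is a radial cut-off function equal to $1$
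  near $Z$.

\item[(B3)] A cobordism can be blown up along an invariant centre $Z$
  with an invariant splitting. Let $c$ be a regular value and let
  $\epsilon$ be small. Then $c$ remains regular and, by reduction in
  stages, $M_c$ is replaced by its blow-up along $(Z\cap
  H^{-1}(c))/\S^1$ with the same weights. If this set is empty, $M_c$
  is unchanged.

\item[(B4)] Every blow-up $M'$ of a closed orbifold $M$ has a
  \textbf{standard cobordism}. Blow up $M\times\C$ along $Z\times\{0\}$
  with weights $(a,1)$ and size $\epsilon$, let $H$ be the squared norm
  of the last coordinate, and restrict to $H>0$. The reduced space is
  $M$ for $c>\epsilon$ and $M'$ for $c<\epsilon$. The only wall is a
  copy of $Z$, with the same structure groups as in $M$ and with
  weights $1$ and~$-a_i$.
\end{itemize}

From now on we identify deformation equivalent closed orbifolds.

\subsection{The singular set of a toral orbifold}\label{sec: toral}

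We call an orbifold \textbf{toral} if it has a presentation $P/T$ with
$T$ a torus. A cobordism is toral if, in addition, its circle action
lifts to $P$ and commutes with $T$. Its reduced spaces are then toral.

For a blow-up of $P/T$, the rotation $e^{2\pi i a}$ of the normal
bundle is at each point the action of an element of the stabiliser.
This element is locally constant and constant along orbits, so it is a
single $g\in T$. If the blow-up is fractional, its centre is a
component of $P^g/T$. Conversely, for $g\neq1$ each component of
$P^g/T$ is the centre of a fractional blow-up, with weights determined
by the eigenvalues of $g$. When $T=\S^1$ and $g=e^{2\pi i/k}$
generates the largest stabiliser, this is the surgery of \cite{NP},
seen on the quotient.

Blow-ups of toral orbifolds and of toral cobordisms are toral. To see
this, choose $\xi$ with $\exp\xi=g^{-1}$. The normal rotation
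$e^{2\pi iat}$ composed with $\exp(t\xi)$ is a circle action near the
centre in $P$. The manifold $\{\mu-\abs{y}^2=\epsilon\}\subset
P\times\C$ thus carries an action of $T\times\S^1$. Where $y\ne0$, it
is equivariantly diffeomorphic to $\{\mu>\epsilon\}\times\S^1$, so we
can glue it to the product of the rest of $P$ with $\S^1$.

Next we estimate orders. Let a finite abelian group $G$ act diagonally
on $\C^N$, and let $g\in G$ act as $e^{2\pi iw}$. The structure groups
in a reduction of $\C^N/G$ by the flow with weights $w$ are stabilisers
for the group $\Gamma=(G\times\R)/\langle(g^{-1},1)\rangle$. The
projection $\Gamma\to\R/\Z$ is a covering of degree $\abs{G}$. If
$w_i\neq0$, the character by which $\Gamma$ acts on $z_i$ therefore
has a kernel of order $\abs{G}\abs{w_i}$. Hence
\begin{equation}\label{eq: order}
  \text{a point with $z_i\ne0$ and $w_i\neq 0$ has order at most
    $\abs{G}\,\abs{w_i}$ in the reduced space.}
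\end{equation}
In particular, a point of an exceptional divisor which lies over $x$
and has $z_i\neq0$ has order at most $\abs{G_x}a_i$. So a mild blow-up
or blow-down with centre $Z$ only creates points of order at most
$\ord Z$, and a fractional blow-up only creates points of order less
than $\ord Z$.

Let $M$ be closed and toral with $\ord M\le k$, where $k\geq2$. The
points of order $k$ form a closed suborbifold. Denote the number of
its components by $c_k(M)$.

\begin{propo}\label{prop: count}
  A mild blow-up whose centre has order less than $k$ preserves $c_k$.
  A fractional blow-up whose centre has order $k$ lowers $c_k$, and
  such a blow-up exists whenever $c_k(M)>0$.
\end{propo}
\begin{proof}
  Neither blow-up creates points of order $k$. The stabiliser in $T$ is
  constant along each component of order $k$. Such a component is
  therefore either disjoint from a given component of $P^g/T$ or
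  contained in it, and in the second case the cut removes it. For
  existence, take any $g\neq1$ in a stabiliser of order $k$.
\end{proof}

\section{Construction of the factorisation}

We first replace wall crossings by mild blow-ups. We then remove the
largest structure groups from a chain of mild blow-ups, and repeat
until only manifolds are left. Up to Section~\ref{sec: nonabelian},
all orbifolds and cobordisms are toral.

\subsection{Crossing a wall by mild blow-ups}\label{sec: euclid}

Let $0$ be a critical value of a cobordism. Restrict to a short
interval around it, and write $M_-$ and $M_+$ for the reduced spaces
below and above. Let $F$ be a wall on the level $0$. The subbundles
$V_\pm$ reduce to suborbifolds $\PP(V_\pm)\subset M_\pm$. Since the
interval is short, the part of $V_-$ that lies over it is a closed
invariant suborbifold $U$ of the cobordism, with normal bundle $V_+$.

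Perform the ordinary blow-up of size $\epsilon$ along $U$. By (B3),
this leaves $M_+$ unchanged and replaces $M_-$ by its ordinary blow-up
along $\PP(V_-)$. The other walls are unaffected. For each distinct
positive weight $w$ of $F$, with weight bundle $V_w$, there is one new
wall $F_w=\PP(V_w)$ on the level $\epsilon w$. Its structure groups
are subgroups of those along $F$. In the usual affine charts of a
blow-up, one reads off its non-zero weights:
\begin{equation}\label{eq: new weights}
  w\;,\qquad w_i-w\ \text{ for $w_i>0$, $w_i\ne w$}\;,\qquad
  w_j\ \text{ for $w_j<0$}\;.
\end{equation}

\begin{propo}[cf.~\cite{GS,Godinho}]\label{prop: one weight}
  Suppose that $F$ is the only wall on its level and that $V_+$ has
  rank one and weight $w$. Then $M_-$ is the blow-up of $M_+$ along
  $\PP(V_+)$ with weights $\abs{w_j}/w$, where $w_j$ runs through the
  negative weights.
\end{propo}
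\begin{proof}
  After blowing up $U$, the only critical level is $\epsilon w$, so
  all reduced spaces below this level are deformation equivalent. At a
  fixed negative level we find $M_-$, by (B2). At a level
  $0<c<\epsilon w$ we find the cut of $M_c$ at $\abs{z}^2=\epsilon$,
  where $z$ is the coordinate on $V_+$. On $M_c$ we have
  \begin{equation*}
    \abs{z}^2=\frac cw+\sum_{w_j<0}\frac{\abs{w_j}}{w}\,\abs{z_j}^2\;.
  \end{equation*}
  For $c$ close to $\epsilon w$, this cut is the stated blow-up.
\end{proof}

Put $m(F)=\max\abs{w_i}$, and define the \textbf{height} of the wall
to be $h(F)=m(F)\ord F$. We call $F$ \textbf{one-sided} if only one of
the numbers $\pm m(F)$ is a weight.

\begin{propo}\label{prop: euclid}
  The orbifolds $M_-$ and $M_+$ are joined by a chain of mild blow-ups
  and blow-downs. Each step belongs to a wall $F$ on the critical
  level, and its centre has order at most $h(F)$. If $F$ is one-sided,
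  then each of its steps is fractional or has a centre of order less
  than $h(F)$.
\end{propo}
\begin{proof}
  Choose a wall $F$. Replacing $H$ by $-H$ if necessary, assume that
  $m=m(F)$ is a weight, and blow up $U$. This removes $F$ from the
  level $0$, and each new wall $F_w$ is alone on its level. The other
  walls on the level $0$ can be treated in turn. So it suffices to
  examine the blow-up of $M_-$ and the walls $F_w$.

  By \eqref{eq: order}, the centre $\PP(V_-)$ has order at most $h(F)$,
  and less than $h(F)$ if $F$ is one-sided.

  By \eqref{eq: new weights}, the wall $F_m$ has the single positive
  weight $m$. Its negative weights have absolute values $m-w_i<m$ and
  $\abs{w_j}\le m$. By Proposition~\ref{prop: one weight}, crossing it
  is a mild blow-up, which is fractional if $F$ is one-sided. By
  \eqref{eq: order}, its centre has order at most $h(F)$.

  For $w<m$, all weights of $F_w$ lie in $[-m,m)$, and they lie in
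  $(-m,m)$ if $F$ is one-sided. Hence $h(F_w)\le h(F)$, with strict
  inequality in the one-sided case. Repeat the procedure for these
  walls. After at most two rounds the number $m$ has decreased. All
  weights stay in the discrete subgroup of $\mathbb{Q}$ generated by
  the original ones, so the procedure terminates.
\end{proof}

\subsection{Exchanging two blow-ups}

Let $M$ be closed, let $M'$ be a mild blow-up of $M$ with centre $Z$
and weights $a$, and let $M_S$ be a fractional blow-up of $M$ with
centre $S$ and weights $b$. Then $S$ is a component of some $P^g/T$,
so it is preserved by the flow that defines $M'$, and it meets $Z$
cleanly. If $S\not\subset Z$, let $M''$ be the blow-up of $M'$ along
the proper transform $S'$ of $S$, with weights $b$. If $S\subset Z$,
put $M''=M'$.

\begin{propo}\label{prop: exchange}
  One can pass from $M_S$ to $M''$ in two stages.
  \begin{itemize}
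  \item[(i)] If $Z\not\subset S$, blow up with weights $a$ along a
    centre of order at most $\ord Z$.
  \item[(ii)] Cross finitely many walls of a cobordism. Each of them
    either has height less than $\ord Z$, or is one-sided of height
    $\ord Z$. If all $a_i<1$, only the first case occurs.
  \end{itemize}
\end{propo}
\begin{proof}
  Let $W$ be the standard cobordism of $M'$, with its wall $Z$ on the
  level $\epsilon$. Restrict $H$ to $(\epsilon/4,4\epsilon)$. Blow up
  $W$ along the proper transform $\widetilde S$ of $S\times\C$, with
  weights $b$ and size $\epsilon'\ll\epsilon$. By (B3), the reduced
  spaces of the new cobordism at $2\epsilon$ and $\epsilon/2$ are $M_S$
  and $M''$. Note that if $S\subset Z$, then $H\ge\epsilon$ on
  $\widetilde S$. We have to determine the walls.

  At a point of $Z\cap S$, choose linear coordinates $x_i$ on $M$ that
  diagonalise both the structure group $G$ and the flow with weights
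  $a$. Put $a_i=0$ in the directions tangent to $Z$, and $b_i=0$ in
  those tangent to $S$. Thus
  \begin{equation*}
    0\le a_i\le1\;,\qquad 0\le b_i<1\;,\qquad \abs{G}\le\ord Z\;.
  \end{equation*}
  Near the corresponding point of the wall, $W$ has a chart with group
  $G$ and coordinates $x_i$ and $y$. The circle acts with weights
  $-a_i$ and $1$, and $\widetilde S=\{x_i=0\text{ for all }b_i>0\}$.

  If $Z\not\subset S$, the proper transform $Z'$ of $Z$ is a wall of
  the new cobordism. It lies on the level $\epsilon$, has the same
  weights as $Z$, and has order at most $\ord Z$. By
  Proposition~\ref{prop: one weight}, it accounts for~(i).

  The remaining fixed points lie on the new exceptional divisor. There
  is one wall $F_{Y,\tau}$ for each component $Y$ of $Z\cap S$ and each
  value $\tau>0$ of the ratios $a_i/b_i$ with $b_i>0$. It is the
  weighted projectivisation of the subbundle over $Y$ on which this
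  ratio equals $\tau$, and it lies on the level
  $\epsilon-\tau\epsilon'$. To find its weights, add to the circle
  action $\tau$ times the flow by which we have cut. The result is
  \begin{equation}\label{eq: mixed}
    1\ \text{ on $y$}\;,\qquad \tau b_j-a_j\ \text{ on $x_j$}\;,\qquad
    -\tau\ \text{ normal to the new exceptional divisor.}
  \end{equation}
  At any point of $F_{Y,\tau}$, some coordinate $x_i$ with $b_i>0$ and
  $a_i=\tau b_i$ is non-zero. By \eqref{eq: order}, the point has order
  at most $\abs{G}b_i$. The products of this number with the absolute
  values of the weights are
  \begin{equation*}
    \abs{G}\,b_i\;,\qquad \abs{G}\,\abs{a_ib_j-a_jb_i}\;,\qquad
    \abs{G}\,a_i\;.
  \end{equation*}
  The first two are less than $\abs{G}$, and the third is at most
  $\abs{G}$. So the height is at most $\ord Z$, and equality requires
  $a_i=1$ for one such index. In that case $\tau=1/b_i>1$ and
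  $-1\le\tau b_j-a_j<\tau$, so that the wall is one-sided.
\end{proof}

\subsection{Lowering the order of the singularities}

\begin{propo}\label{prop: lowering}
  Let $k\ge2$. Suppose that two closed orbifolds of order less than $k$
  are joined by a chain of mild blow-ups and blow-downs through
  orbifolds of order at most $k$. Then they are joined by such a chain
  through orbifolds of order less than $k$.
\end{propo}
\begin{proof}
  All orbifolds in this proof have order at most $k$. Call a mild
  blow-up \emph{low} if its centre has order less than $k$, and
  \emph{admissible} if it is low or fractional. By
  Proposition~\ref{prop: count}, admissible blow-ups do not increase
  $c_k$, and low ones preserve it.

  \smallskip\noindent\emph{Step 1: Every mild blow-up $M'$ of an
    orbifold $M$ can be replaced by a chain of admissible blow-ups and
    blow-downs.}

  We argue by induction on $c_k(M)$. If it vanishes, the blow-up is
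  low. Otherwise choose a fractional blow-up $M_S$ with
  $c_k(M_S)<c_k(M)$, and follow the route $M$, $M_S$, $M''$, $M'$. The
  first and last parts are fractional or trivial. The middle part is
  described by Proposition~\ref{prop: exchange}. Stage~(i) is covered
  by the induction hypothesis, and stage~(ii) is a chain of admissible
  steps by Proposition~\ref{prop: euclid}.

  \smallskip
  Write $A\approx_c B$ if $A$ and $B$ are joined by admissible steps
  through orbifolds with $c_k\le c$.

  \smallskip\noindent\emph{Step 2: If $A\approx_cB$ and
    $c_k(A),c_k(B)<c$, then $A\approx_{c-1}B$.}

  For $c_k(M)<c$, put $R(M)=M$. For $c_k(M)=c$, let $R(M)=M_S$ be any
  fractional blow-up with $\ord S=k$. It suffices to show that the
  $\approx_{c-1}$--class of $R(M)$ is independent of $S$, and does not
  change when $M$ is replaced by an admissible blow-up $M'$. This is
  clear if $c_k(M)<c$, so assume that $c_k(M)=c$.

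  Let $Z$ be the centre of $M'$, and apply Proposition~\ref{prop:
    exchange}. Stage~(i) is an admissible blow-up of $M_S$. Since
  $\ord Z<k$ or all $a_i<1$, the walls of stage~(ii) have height less
  than $k$. By Proposition~\ref{prop: euclid}, they can be crossed by
  low steps. Therefore
  \begin{equation}\label{eq: diamond}
    M_S\approx_{c-1}M''\;.
  \end{equation}

  If $\ord Z=k$, then $M'$ is a fractional blow-up and $c_k(M')<c$. It
  follows that $M''\approx_{c-1}M'$, and hence $M_S\approx_{c-1}M'$.
  This proves the invariance in this case. It also proves the
  independence of $S$, because $M'$ can be any other choice of $R(M)$.

  If $\ord Z<k$, then $c_k(M')=c$, and the points of order $k$ on $S$
  survive in $M'$. So $M''$ is a possible choice of $R(M')$, and
  \eqref{eq: diamond} is the required invariance.

  \smallskip
  By Step~1, the two given orbifolds are $\approx_c$--equivalent for
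  some $c$. By Step~2, they are $\approx_0$--equivalent.
\end{proof}

\subsection{Arbitrary structure groups}\label{sec: nonabelian}

\begin{propo}\label{prop: toral}
  Every closed symplectic orbifold $M$ has a toral iterated ordinary
  blow-up $t(M)$, whose deformation class depends only on that of $M$,
  with the following properties. If $M$ is a manifold, then $t(M)=M$.
  If $M_-$ and $M_+$ are regular reduced spaces of a cobordism, then
  $t(M_-)$ and $t(M_+)$ are regular reduced spaces of a toral
  cobordism.
\end{propo}
\begin{proof}
  Let $P/G$ be the presentation by the frame bundle of a closed
  orbifold or of a cobordism. Put $\Gamma=G$ in the first case and
  $\Gamma=G\times\S^1$ in the second. Suppose that a finite list of
  $\Gamma$--equivariant line bundles on $P$ is given. For $x\in P$, let
  $K_x$ be the normal subgroup of the stabiliser $\Gamma_x$ that acts
  trivially on all their fibres. Let $\iota(x)$ be the codimension of
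  the fixed subspace $V^{K_x}$ in $V=T_xP/\ker\omega$.

  For a point $y$ of the slice $V$ we have $K_y=K_x\cap\Gamma_y$. Hence
  $\iota(y)\le\iota(x)$, with equality if and only if $y\in V^{K_x}$.
  The locus where $\iota$ is maximal is therefore a closed invariant
  symplectic suborbifold. If the maximum is positive, perform the
  ordinary blow-up along this locus. This can be done on $P$ itself,
  without changing the group. Pull back the line bundles, and add the
  bundle of the exceptional divisor to the list. At a point $[v]$ over
  $x$, the new group $K'$ is the stabiliser of the normal vector $v$ in
  $K_x$. As a representation of $K'$, the new slice is isomorphic to
  $V$, and its fixed subspace contains $V^{K_x}\oplus\C v$. So the
  maximum of $\iota$ has dropped.

  Start with the empty list and continue until $\iota\equiv0$. By
  effectivity, all groups $K_x$ are then trivial. Thus $G$ acts freely
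  on the fibre product of the unit circle bundles. The quotient is a
  manifold with a torus action, and it gives a toral presentation.

  For a closed orbifold this defines $t(M)$. The centres are canonical,
  so (B1) shows that $t(M)$ depends only on the deformation class of
  $M$. At a point of a regular level of a cobordism, $\Gamma_x$ is the
  structure group in the reduced space, and $V$ is the sum of the
  tangent space of the reduced space and a trivial representation. The
  two functions $\iota$ therefore agree. By (B3), the procedure for the
  cobordism induces the procedure for $M_\pm$, apart from steps whose
  centre misses the level. These only add trivial bundles.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Birational manifolds are birational as orbifolds by (B4). Conversely,
let two manifolds be birational as orbifolds. By
Proposition~\ref{prop: toral}, we may assume that all cobordisms in the
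chain are toral. Proposition~\ref{prop: euclid} replaces them by a
finite chain of mild blow-ups and blow-downs. Applying
Proposition~\ref{prop: lowering} repeatedly, we arrive at a chain in
which every orbifold has order~$1$. It consists of manifolds and of
ordinary blow-ups and blow-downs along submanifolds.

Finally, let $M$ be any closed symplectic orbifold. By
Proposition~\ref{prop: count}, finitely many fractional blow-ups turn
$t(M)$ into a manifold. By (B4), this manifold is birational to $M$ as
an orbifold. \qed

\section{Applications}

\subsection{Resolutions of reduced spaces}

By a \textbf{resolution} of a closed symplectic orbifold we mean here a
manifold obtained from it by weighted blow-ups, such as the one
constructed in \cite{NP}. By Theorem~\ref{main}, any two resolutions
are birational.

\begin{coro}
  Let a compact connected Lie group act in a Hamiltonian way on a
  closed connected symplectic manifold. Let $\lambda$ and $\lambda'$ be
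  regular values in the image of the moment map $\Phi$ that lie in the
  open positive Weyl chamber. Then the resolutions of the reduced
  spaces at $\lambda$ and $\lambda'$ are birational. If the two reduced
  spaces are smooth, they are themselves birational.
\end{coro}
\begin{proof}
  The preimage of the open chamber is a Hamiltonian manifold for the
  maximal torus $T$, and $\Phi$ maps it properly and with connected
  fibres onto a convex set \cite{LMTW}. Moving $\lambda$ and $\lambda'$
  slightly only deforms the reduced spaces. We may thus assume that the
  line through them is a fibre of the projection to the dual Lie
  algebra of a subtorus $T'$ of codimension one and, by Sard's theorem,
  that it lies over a regular value of the moment map of $T'$. Let $I$
  be an open segment of this line that extends slightly beyond
  $\lambda$ and $\lambda'$. After dividing by the kernel of the action,
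  $\Phi^{-1}(I)/T'$ is a cobordism between the two reduced spaces.
\end{proof}

\subsection{Hamiltonian $\S^1$--manifolds are birational to products}

\begin{theorem}\label{product}
  Let $M$ be a closed connected symplectic manifold with a non-trivial
  Hamiltonian circle action. Let $F$ be the minimum of the Hamiltonian
  and $p$ its codimension. Then $M\sim F\times\CP{p}$.
\end{theorem}
\begin{proof}
  For a complex vector bundle $E\to F$, write $B(F,E)$ for the
  projective bundle $\PP(E\oplus\C)$ with a coupling form with small
  fibres. We first show that
  \begin{equation}\label{eq: linearise}
    M\sim B(F,\nu)\;,
  \end{equation}
  where $\nu$ is the normal bundle of $F$. We may assume that the
  action is effective and that $H(F)=0$. The function $H+\abs{z}^2$
  makes $\{H+\abs{z}^2>0\}\subset M\times\C$ into a cobordism. Its
  reduced space at a high level is $M$. At a small level it is an
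  orbifold that depends only on the action near $F$. Starting instead
  from the linear action on $B(F,\nu)$ with the same weights, we reach
  the same orbifold. Theorem~\ref{main} gives \eqref{eq: linearise}.

  Next let $Z\subset F$ be a symplectic submanifold, and let $\pi:F'\to
  F$ be the blow-up along $Z$, with exceptional divisor $D$. Let the
  circle act on $B(F,E)$ by rotating $E$, and blow up $Z$ in this
  manifold. The new minimum is $F'$, with normal bundle
  $\pi^*E\otimes\mathcal{O}(-D)$. By \eqref{eq: linearise},
  \begin{equation}\label{eq: twist}
    B(F,E)\sim B\bigl(F',\pi^*E\otimes\mathcal{O}(-D)\bigr)\;.
  \end{equation}

  We now prove that $B(F,E)\sim F\times(\CP{1})^p$ by induction on the
  rank $p$ of $E$. Deform the form on $F$ so that it is the curvature
  of a line bundle $L$. By the theorem of Donaldson and Auroux
  \cite{Auroux}, for large $k$ the bundle $E\otimes L^k$ has a
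  transverse section $s$ whose zero set $Z$ is symplectic and whose
  normal derivative along $Z$ is homotopic, through isomorphisms, to a
  complex linear one.

  If $p=1$, then $F'=F$ and \eqref{eq: twist} gives $B(F,E)\sim
  B(F,L^{-k})$. The same holds for the trivial bundle, so $B(F,E)\sim
  F\times\CP{1}$.

  If $p>1$, homotope $s$ near $Z$ to the tautological section. It then
  spans a line subbundle of $\pi^*E$ over all of $F'$. So by
  \eqref{eq: twist} we have $B(F,E)\sim B(F',E'\oplus\Lambda)$ with
  $\Lambda$ a line bundle. The action that rotates $\Lambda$ has the
  hypersurface $B(F',E')$ as its minimum. By \eqref{eq: linearise} and
  the case $p=1$, it follows that $B(F,E)\sim B(F',E')\times\CP{1}$.
  This completes the induction, because $F'\sim F$ and birational
  equivalence is compatible with products.

  Taking $F$ to be a point shows that $(\CP{1})^p\sim\CP{p}$.
\end{proof}

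\begin{coro}
  A closed symplectic manifold is birational to one with a non-trivial
  Hamiltonian circle action if and only if it is birational to a
  product $X\times\CP{1}$. For such an action, the minimum and the
  maximum become birational after multiplication by projective spaces.
  If either of them is a point, the manifold is birational to
  $\CP{n}$.
\end{coro}

\subsection{Additive invariants localise}

\begin{defi}
  An \textbf{additive invariant} assigns to each deformation class of
  closed connected symplectic manifolds an element $\chi(X)$ of an
  abelian group $A$, in such a way that
  \begin{equation*}
    \chi(X')=\chi(X)+(r-1)\,\chi(Z)
  \end{equation*}
  whenever $X'$ is the blow-up of $X$ along a connected submanifold $Z$
  of codimension $r$.
\end{defi}

The following is a symplectic analogue of a consequence of the
Bia{\l}ynicki-Birula decomposition and of Bittner's presentation of the
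Grothendieck group of varieties \cite{Bittner}.

\begin{theorem}\label{localisation}
  Let $\chi$ be an additive invariant, and let $F_i$ be the components
  of the fixed point set of a Hamiltonian circle action on a closed
  connected symplectic manifold $M$. Then $\chi(M)=\sum_i\chi(F_i)$.
\end{theorem}
\begin{proof}
  \emph{Step 1: Projective bundles over manifolds.} Let $E$ be a bundle
  of rank $r$ over a manifold $F$. In $B(F,E)\times\CP{1}$, cut down to
  the region $\abs{v}^2\ge\epsilon_1$,
  $\abs{v}^2+\abs{z}^2\ge\epsilon_2$, where $v\in E$ and $z$ is a
  coordinate on $\CP{1}$. For small $0<\epsilon_1<\epsilon_2$, the
  resulting manifolds are deformation equivalent. If
  $\epsilon_1\ll\epsilon_2$, we have blown up $F\times\{0\}$ and then
  $F\times\CP{1}$. If $\epsilon_1$ is close to $\epsilon_2$, we have
  blown up $F\times\CP{1}$ and then $\PP(E)\times\{0\}$. Comparing the
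  two gives $\chi(\PP(E))=r\chi(F)$.

  \smallskip
  We will extend $\chi$ to closed toral orbifolds, by induction on the
  dimension $2n$. An ineffective orbifold gets the value of the
  underlying effective one. The extension will have two properties.
  \begin{itemize}
  \item[(W)] Crossing a wall $F$ of a toral cobordism downwards
    increases $\chi$ by $(q-p)\chi(F)$, where $p$ and $q$ are the ranks
    of $V_+$ and $V_-$. In particular, by (B4), the blow-up formula
    holds for weighted blow-ups.
  \item[(P)] Let $F=P/T$ be possibly ineffective, and let $V$ be a
    bundle of rank $r$ over it with positive weights $w$, such that
    $e^{2\pi iw}$ is the action of an element of $T$. Then the
    reduction $\PP(V)$ of $V$ at a small positive level satisfies
    $\chi(\PP(V))=r\chi(F)$.
  \end{itemize}
  Here $2n$ is the dimension of the reduced spaces. The case $n=0$ is
  trivial. Assume that both properties hold in dimensions less than
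  $2n$.

  \smallskip\noindent\emph{Step 2: The extension and property (W).}
  Consider pairs $(M,u)$ with $\dim M=2n$ and $u\in A$. Let a blow-up
  add $(r-1)\chi(Z)$ to $u$, and let a downward wall crossing add
  $(q-p)\chi(F)$. We claim that Propositions~\ref{prop: one
    weight}--\ref{prop: lowering} hold for pairs.

  For Proposition~\ref{prop: one weight}, this holds because
  $\chi(\PP(V_+))=\chi(F)$. For the blow-up of $U$ in
  Proposition~\ref{prop: euclid}, let $r_w$ be the rank of $V_w$, and
  let $r_{<w}$ and $r_{>w}$ count the smaller and the larger positive
  weights. By (P), we need the identity
  \begin{equation*}
    (q-p)+(p-1)q=\sum_w r_w\,(q-1+r_{<w}-r_{>w})\;.
  \end{equation*}
  It follows from $\sum r_w=p$ and
  \begin{equation}\label{eq: cancel}
    \sum_w r_w\,(r_{<w}-r_{>w})=0\;.
  \end{equation}

  In Proposition~\ref{prop: exchange}, fix a component $Y$ of $Z\cap
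  S$. Let $\alpha$, $\beta$ and $\gamma$ count the coordinates with
  $a_i>0=b_i$, with $b_i>0=a_i$, and with $a_i,b_i>0$ respectively. By
  the blow-up formula in lower dimensions,
  \begin{equation*}
    \chi(S')=\chi(S)+\sum_Y(\alpha-1)\chi(Y)\;,\qquad
    \chi(Z')=\chi(Z)+\sum_Y(\beta-1)\chi(Y)\;.
  \end{equation*}
  These expressions vanish when the proper transform is empty. By
  \eqref{eq: mixed}, (P) and \eqref{eq: cancel}, the walls $F_{Y,\tau}$
  contribute $\gamma(\alpha-\beta)\chi(Y)$ in total. The routes from
  $M$ to $M''$ through $M_S$ and through $M'$ contain the same
  multiples of $\chi(S)$ and of $\chi(Z)$. They also contain the same
  multiple of $\chi(Y)$, since
  \begin{equation*}
    (\alpha+\gamma-1)(\beta-1)+\gamma(\alpha-\beta)
    =(\beta+\gamma-1)(\alpha-1)\;.
  \end{equation*}
  The proof of Proposition~\ref{prop: lowering} only uses these
  substitutions, so it applies to pairs without change.

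  It follows that any toral chain from a manifold $X$ to a manifold
  $X'$ adds the same amount to $u$ as some chain of manifolds, namely
  $\chi(X')-\chi(X)$. Every toral orbifold is joined to a manifold by
  such a chain. So $\chi$ has a unique extension to dimension $2n$ that
  satisfies~(W).

  \smallskip\noindent\emph{Step 3: Circle actions.} Put
  $\delta(V)=\chi(\PP(V))-r\chi(F)$. Let $N$ be a closed toral orbifold
  of dimension $2n$, with an effective Hamiltonian circle action that
  lifts to a toral presentation. Let $F_i$ be its fixed components,
  with $p_i$ positive and $q_i$ negative weights. Let $F_0$ be the
  minimum and $\nu$ its normal bundle. Properties (W) and (P), applied
  to the reduced spaces of $N$, give $\sum_i(q_i-p_i)\chi(F_i)=0$. The
  cobordism $N\times\C$ from the proof of Theorem~\ref{product} gives
  \begin{equation*}
    \chi\bigl(\PP(\nu\oplus\C)\bigr)-\chi(N)
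    =\sum_{i\neq0}(q_i-p_i-1)\,\chi(F_i)\;,
  \end{equation*}
  where $\nu$ carries the weights of the action and $\C$ has weight
  $1$. Combining the two equations, we obtain
  \begin{equation}\label{eq: defect}
    \chi(N)-\sum_i\chi(F_i)=\delta(\nu\oplus\C)\;.
  \end{equation}

  \smallskip\noindent\emph{Step 4: Property (P).} We show by induction
  on $r$ that $\delta(V)=0$ when $\dim\PP(V)=2n$. If $r=1$, the
  effective orbifolds underlying $\PP(V)$ and $F$ agree. Let $r\ge2$.

  Suppose that the stabilisers on $P$ are not all equal. Choose $g$ in
  a largest stabiliser that acts non-trivially on $P$, and let $S$ be a
  component of $P^g/T$ through a point with this stabiliser. Form the
  fractional blow-up $F'$ along $S$ and its standard cobordism $W$.
  Neither construction requires effectivity.

  The pull-back of $V$ to $F\times\C$ descends to $W$. Indeed, near $S$
  we may identify $V$ with the pull-back of its restriction to $S$. The
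  circle action used for the cut in Section~\ref{sec: toral} then lifts
  to $V$, once we compose it with suitable rotations of the
  eigenbundles of $g$. Give $\PP(V)\to W$ a coupling form with small
  fibres, using a connection for which the circle acts horizontally
  near two regular levels on either side of the wall. This is a toral
  cobordism from $\PP(V)$ down to a bundle $\PP(V')$ over $F'$. Its
  walls are the weighted projectivisations of the summands of a
  splitting of $V|_S$, ordered by the ratio of the two weights. By (P)
  in lower dimensions and \eqref{eq: cancel}, their total contribution
  is $r$ times that of the wall $S$ of $W$. Hence
  $\delta(V')=\delta(V)$. As in Proposition~\ref{prop: count}, finitely
  many such steps make the stabiliser constant.

  Now the effective orbifold underlying $F$ is a manifold. Split $V$
  according to the weights and the characters of the stabiliser. There
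  are three cases.

  If there is only one summand, a twist of $V$ by a character of $T$
  descends to the manifold. Then $\PP(V)$ is an ordinary projective
  bundle, and Step~1 applies.

  If there are several summands and $r\ge3$, let the circle act on
  $N=\PP(V)$ by rotating a summand of rank $r_1\le r/2$. By (P) in
  lower dimensions, $\sum\chi(F_i)=r\chi(F)$. Equation~\eqref{eq:
    defect} therefore identifies $\delta(V)$ with the value of $\delta$
  on a bundle of rank $r_1+1<r$, which is zero.

  If there are two summands and $r=2$, the fibres of $\PP(V)$ are
  spheres with at most two cone points. These lie on the two sections
  fixed by the fibrewise rotation. Equivariant fractional blow-ups
  along the singular sections produce a manifold $N$. As the centres
  have codimension one, they change neither $\chi$ nor the effective
  fixed components. The effective action on $N$ has weight $1$ along
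  its minimum, so the right-hand side of \eqref{eq: defect} vanishes by
  Step~1. Hence $\delta(V)=0$.

  This completes the induction on $n$. The theorem is now \eqref{eq:
    defect} for $N=M$.
\end{proof}

\begin{remark}
  We close with a conditional consequence, on which nothing above
  depends. Let $s(X)$ be the number of one-dimensional factors of the
  even part of the big quantum cohomology of $X$, at a generic
  parameter and over an algebraically closed field. Iritani
  \cite{Iritani} decomposed the quantum cohomology of a projective
  blow-up into that of the original manifold and $r-1$ copies of that
  of the centre, and the recent preprint \cite{Cai} gives a version for
  symplectic blow-ups. If one grants this decomposition in the form
  that $s$ is an additive invariant, then Theorem~\ref{localisation}
  gives $s(M)=\sum s(F_i)$. In particular, every closed Hamiltonian
  $\S^1$--manifold with isolated fixed points then has generically
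  semisimple quantum cohomology.
\end{remark}

\begin{thebibliography}{AKMW02}

\bibitem[AB24]{AB} M.~Abouzaid and S.~Bai, \emph{Bordism and resolution
    of singularities}, arXiv:2412.04451.

\bibitem[AKMW02]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, and
  J.~W{\l}odarczyk, \emph{Torification and factorization of birational
    maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem[Aur97]{Auroux} D.~Auroux, \emph{Asymptotically holomorphic
    families of symplectic submanifolds}, Geom. Funct. Anal.
  \textbf{7} (1997), 971--995.

\bibitem[Bit04]{Bittner} F.~Bittner, \emph{The universal Euler
    characteristic for varieties of characteristic zero}, Compos.
  Math. \textbf{140} (2004), 1011--1032.

\bibitem[BR19]{BR} D.~Bergh and D.~Rydh, \emph{Functorial
    destackification and weak factorization of orbifolds},
  arXiv:1905.00872.

\bibitem[Cai26]{Cai} J.~Cai, \emph{The quartic threefold is
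    symplectically irrational}, arXiv:2605.29143.

\bibitem[CDH17]{CDH} B.~Chen, C.-Y.~Du, and J.~Hu, \emph{Weighted
    blowup correspondence of orbifold Gromov--Witten invariants and
    applications}, arXiv:1712.01478.

\bibitem[CFM08]{CFM} G.~Cavalcanti, M.~Fernández, and V.~Muñoz,
  \emph{Symplectic resolutions, Lefschetz property and formality}, Adv.
  Math. \textbf{218} (2008), 576--599.

\bibitem[Che17]{Chen} W.~Chen, \emph{Resolving symplectic orbifolds
    with applications to finite group actions}, arXiv:1708.09428.

\bibitem[God01]{Godinho} L.~Godinho, \emph{Blowing up symplectic
    orbifolds}, Ann. Global Anal. Geom. \textbf{20} (2001), 117--162.

\bibitem[GS89]{GS} V.~Guillemin and S.~Sternberg, \emph{Birational
    equivalence in the symplectic category}, Invent. Math. \textbf{97}
  (1989), 485--522.

\bibitem[HLR08]{HLR} J.~Hu, T.-J.~Li, and Y.~Ruan, \emph{Birational
    cobordism invariance of uniruled symplectic manifolds}, Invent.
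  Math. \textbf{172} (2008), 231--275.

\bibitem[Iri23]{Iritani} H.~Iritani, \emph{Quantum cohomology of
    blowups}, arXiv:2307.13555.

\bibitem[Ler95]{Lerman} E.~Lerman, \emph{Symplectic cuts}, Math. Res.
  Lett. \textbf{2} (1995), 247--258.

\bibitem[LMTW98]{LMTW} E.~Lerman, E.~Meinrenken, S.~Tolman, and
  C.~Woodward, \emph{Nonabelian convexity by symplectic cuts}, Topology
  \textbf{37} (1998), 245--259.

\bibitem[LR09]{LR} T.-J.~Li and Y.~Ruan, \emph{Symplectic birational
    geometry}, arXiv:0906.3265.

\bibitem[LT97]{LT} E.~Lerman and S.~Tolman, \emph{Hamiltonian torus
    actions on symplectic orbifolds and toric varieties}, Trans. Amer.
  Math. Soc. \textbf{349} (1997), 4201--4230.

\bibitem[McD09]{McDuff} D.~McDuff, \emph{Hamiltonian $S^1$-manifolds
    are uniruled}, Duke Math. J. \textbf{146} (2009), 449--507.

\bibitem[MMR20]{MMR} L.~Martín-Merchán and J.~Rojo, \emph{Resolution of
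    $4$-dimensional symplectic orbifolds}, arXiv:2003.08191.

\bibitem[Mor96]{Morelli} R.~Morelli, \emph{The birational geometry of
    toric varieties}, J. Algebraic Geom. \textbf{5} (1996), 751--782.

\bibitem[MR18]{MR} V.~Muñoz and J.~A.~Rojo, \emph{Symplectic resolution
    of orbifolds with homogeneous isotropy}, arXiv:1805.01160.

\bibitem[New42]{Newman} M.~H.~A.~Newman, \emph{On theories with a
    combinatorial definition of ``equivalence''}, Ann. of Math. (2)
  \textbf{43} (1942), 223--243.

\bibitem[NP07]{NP} K.~Niederkrüger and F.~Pasquotto, \emph{Resolution
    of symplectic cyclic orbifold singularities}, arXiv:0707.4141.

\bibitem[NP09]{NP2} K.~Niederkrüger and F.~Pasquotto,
  \emph{Desingularisation of orbifolds obtained from symplectic
    reduction at generic coadjoint orbits}, arXiv:0902.0149.

\bibitem[W{\l}o03]{Wlodarczyk} J.~W{\l}odarczyk, \emph{Toroidal
    varieties and the weak factorization theorem}, Invent. Math.
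  \textbf{154} (2003), 223--331.

\end{thebibliography}

\end{document}
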